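\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\PsDO}{\Psi\mathrm{DO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\RE}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Quantum limits on K\"ahler manifolds]
{On the quantum limits of geometric operators on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every negatively curved metric in a K\"ahler class has the following property. For all Hermitian vector bundles, all unitary connections and all potentials at once, the mass of the eigensections of the associated Laplace type operator equidistributes in phase space, with no exceptional subsequence. For these metrics we deduce quantum unique ergodicity for primitive co-closed $(p,q)$-forms, and for each of the natural invariant subspaces of the Laplace-Beltrami operator and of the Spin$^{\C}$-Dirac operators. The limits are the states which Jakobson, Strohmaier and Zelditch obtained along subsequences of density one. No assumption is made on the dimension, the pinching or the frame flow.
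\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected Riemannian manifold of negative curvature, and let $\phi_j$ be an orthonormal basis of Laplace eigenfunctions. The quantum ergodicity theorem \cite{Shn,Zel,CdV} gives a subsequence of density one along which
\begin{gather}\label{que}
 \langle A\phi_j,\phi_j\rangle\to\int_{T_1^*X}\sigma_A\,d\mu_L
\end{gather}
for all pseudodifferential operators $A$ of order zero. Here $\sigma_A$ is the principal symbol and $\mu_L$ is the normalized Liouville measure. The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} asserts that (\ref{que}) holds for the whole sequence. Lindenstrauss \cite{Li} proved this for Hecke eigenfunctions on compact congruence surfaces. Without Hecke operators one has lower bounds for the entropy of the possible limits \cite{An08,AN}, full support on surfaces \cite{DJN}, and restrictions on the support for complex hyperbolic manifolds \cite{ADM}. A recent survey is \cite{No}.

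For differential forms and spinors a quantum limit also records a polarization, which is transported by the frame flow \cite{JS}. On a K\"ahler manifold of complex dimension $m$ the K\"ahler identities force the existence of several limits. Jakobson, Strohmaier and Zelditch \cite{JSZ} decomposed the spaces of forms and of spinors into finitely many invariant subspaces. Assuming that the $U(m)$-frame flow is ergodic, they proved convergence in each subspace along a subsequence of density one. The analogue of the Rudnick--Sarnak conjecture is then that these subspaces carry no other quantum limits.

In this paper we prove this for almost every negatively curved metric in a K\"ahler class. The metrics have the form $\omega+\I\partial\bar\partial\varphi$, where $\varphi$ is a single smooth random potential which does not depend on the eigenvalue. For example, almost surely \emph{every} sequence of normalized primitive co-closed $(p,q)$-eigenforms with eigenvalues tending to infinity satisfies
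\begin{gather}\label{queforms}
 \langle A\phi_j,\phi_j\rangle\to\frac{1}{\rk\sigma_P}\int_{T_1^*X}\tr(\sigma_P\,\sigma_A)\,d\mu_L,
\end{gather}
where $\sigma_P(\xi)$ projects onto the primitive $(p,q)$-forms of the complex hyperplane orthogonal to $\xi$. The case $p=q=0$ is (\ref{que}).

These statements follow from our main result, Theorem \ref{main}, in which the null set of metrics is chosen before the operator. Outside this one null set, (\ref{que}) holds for scalar symbols and for all eigensections of all operators $\nabla^*\nabla+V$ on all Hermitian bundles over $X$. Thus for a typical K\"ahler metric no smooth gauge field, potential or finite covering produces a scar. To determine the polarization we need ergodicity of the $U(m)$-frame flow. The results of \cite{BG,CLMS} do not cover all even $m$, so we include a proof in Section \ref{kahler}.

The main theorem is proved by propagating an eigensection of frequency $\lambda$ for a time $N\log\lambda$, with $N$ arbitrarily large, under an equation that contains the observable as a complex damping term. The kernel of this evolution is a sum over geodesics. We bound its mean square by the diagonal terms, up to a small exponential loss. K\"ahler variations of the metric never have a sign, and we separate different geodesics by means of potentials with a logarithmic pole. The kernel depends holomorphically on the lower order terms of the operator, and this lets us treat all operators at once.

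Several of these ideas have earlier sources. The diagonal approximation and the role of self-encounters of orbits come from the physics literature \cite{Berry,SR}. Sums over geodesics at logarithmic times go back to B\'erard \cite{Berard}, and WKB expansions for large multiples of $\log\lambda$ were used by Anantharaman \cite{An08}. Damped propagators were related to pressure and large deviations in \cite{An10,Sch}. The closest work is that of Ingremeau and Vogel \cite{IV1,IV2}, who made the phases of different trajectories independent by random perturbations depending on the semiclassical parameter; see also \cite{ER,Moy}. Quantum unique ergodicity for random non-local perturbations of a Laplacian was obtained in \cite{CG}.

\section{K\"ahler manifolds}\label{kahler}

Throughout, $X$ is a compact connected K\"ahler manifold of real dimension $n=2m$ with complex structure $J$. Negative curvature means negative sectional curvature, and $\pi:T_1^*X\to X$ is the projection.

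\subsection{The $U(m)$-frame flow}

The unitary frames form a principal $U(m-1)$-bundle $U_mX$ over $T_1^*X$. Parallel transport along the geodesic determined by the first vector defines the $U(m)$-frame flow. The following is due to Brin and Gromov \cite{BG} if $m$ is odd or $m=2$. For even $m\ne4,28$ it was proved in \cite{CLMS} under a pinching condition.

\begin{pro}\label{frame}
If $X$ is negatively curved, then the $U(m)$-frame flow is ergodic.
\end{pro}
\begin{proof}
Identify vectors and covectors. If the flow is not ergodic, it preserves a smooth reduction of $U_mX$ to a proper closed subgroup of $U(m-1)$ (see \cite{Lef} and \cite[Section 2.3]{CLMS}). By the Peter--Weyl theorem this subgroup fixes a tensor which $U(m-1)$ does not fix. Put $\mathcal T=T^{1,0}X$. We obtain a bundle $E=\mathcal T^{\otimes r}\otimes(\mathcal T^*)^{\otimes s}$ and a smooth section $u$ of $\pi^*E$, parallel along the geodesic flow, such that $u(v)$ is not fixed by the stabilizer of $v$ in $U(m)$.

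In negative curvature a smooth invariant section has finite Fourier degree on the fibers \cite[Theorem 4.1]{GPSU}. Thus $u$ is a polynomial in $z=v^{1,0}$ and $\bar z$. Write $u=\sum u_l$, where $u_l$ has weight $l$ under $z\mapsto e^{\I t}z$. Invariance means $(\nabla_z+\nabla_{\bar z})u=0$, and the two operators shift the weight by $1$ and $-1$. If $l$ is the lowest weight that occurs, then $\nabla_{\bar z}u_l=0$.

After multiplying its terms by powers of $|z|^2$, we regard $u_l$ as a tensor field on $X$ of bidegree $(a,b)$ in $(z,\bar z)$, with $a-b=l$. Covariant derivatives of type $(0,1)$ commute. Hence $(\nabla^{0,1})^ku_l$ is a polynomial of degree $k$ in a further variable $\bar w$, and it is annihilated by $\bar z\cdot\partial_{\bar w}$. By the representation theory of $sl_2(\C)$ this operator is injective when $k>b$. So there is a largest $k$ with $(\nabla^{0,1})^ku_l\neq0$. Under the parallel isomorphism $\overline{\mathcal T}{}^*\cong\mathcal T$, this tensor is a holomorphic section of
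\[
 \mathcal T^{\otimes(k+b+r)}\otimes(\mathcal T^*)^{\otimes(a+s)}.
\]
We have $c_1(X)<0$. On such a manifold a non-zero holomorphic section of $\mathcal T^{\otimes i}\otimes(\mathcal T^*)^{\otimes i'}$ exists only if $i\le i'$. This is Kobayashi's consequence \cite{Ko} of the Aubin--Yau theorem. Therefore $l\ge r-s+k$.

The same argument for $\bar u$ shows that the highest weight is at most $r-s$. Hence $u=u_{r-s}$ and $k=0$, both for $u$ and for $\bar u$. So $u$ is a parallel tensor field. The metric is locally irreducible and not Ricci flat, and if it is locally symmetric it has rank one. By Berger's classification \cite[Chapter 10]{Besse} its holonomy group is $U(m)$. It follows that $u(v)$ is fixed by the stabilizer of $v$, a contradiction.
\end{proof}

\subsection{Random K\"ahler metrics}\label{random}

Let $(e_j)_{j\ge1}$ be a real orthonormal basis of Laplace eigenfunctions of some fixed metric on $X$, ordered by eigenvalue. Choose $c_j>0$ with
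\begin{gather}\label{decay}
 c_j=O(j^{-k})\quad\text{and}\quad c_j^{-1}=O\big(\exp(j^{1/k})\big)\qquad\text{for every }k\in\N,
\end{gather}
for instance $c_j=\epsilon\, e^{-(\log j)^2}$. Let $\theta=(\theta_j)$ be independent random variables with a common density in $C_c^\infty(-1,1)$. For a closed real $(1,1)$-form $\omega$ put
\begin{gather}
 \omega_\theta=\omega+\I\partial\bar\partial\sum_j c_j\theta_je_j .
\end{gather}
The series converges in $C^\infty$, uniformly on $[-1,1]^{\N}$. Let $\mathcal O$ be the open set of those $\theta$ for which $\omega_\theta$ is the K\"ahler form of a negatively curved metric $g_\theta$. If $\omega$ is itself negatively curved and $\epsilon$ is small, then $\mathcal O$ is the whole cube.

Our theorems hold for almost every $\theta\in\mathcal O$, for every $\omega$. The exceptional potentials are therefore negligible for all translates of one compactly supported measure, which is the meaning given to ``almost every'' in \cite{HSY}. Letting $\epsilon\to0$ shows that the remaining metrics are $C^\infty$-dense among the negatively curved metrics of the class.

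It is enough to argue locally in $\mathcal O$. We fix a product $\mathcal B\subset\mathcal O$ of compact intervals, all but finitely many equal to $[-1,1]$, on which
\begin{gather}\label{compare}
 \tfrac14g_*\le g_\theta\le4g_*
\end{gather}
for one member $g_*$ of the family. The interiors of countably many such boxes cover $\mathcal O$. We multiply finitely many of the densities by smooth cutoffs which are positive exactly inside the corresponding intervals, and write $\Ex$ for the expectation in the resulting product measure on $\mathcal B$. After rescaling, all $g_\theta$ have injectivity radius greater than $100$.

The metric $g_\theta$ is affine in $\theta$. The tensors $g_\theta$ and $\partial_{\theta_j}g_\theta$ are bounded in $C^\infty$, uniformly in $\theta$ and $j$. All constants in Sections \ref{waves} and \ref{orth} are uniform in $\theta\in\mathcal B$.

\section{Spherical waves on the universal cover}\label{waves}

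Write $X=\Gamma\backslash\tilde X$ and fix a bounded fundamental domain $D$. Let $r=r_\theta(x,y)$ and $r_*(x,y)$ be the distances of $g_\theta$ and $g_*$ on $\tilde X$. The measures $dx,dy$ are those of $g_*$. Let $W$ be the gradient of $r$ in $x$, and let $c:[0,1]\to\tilde X$ be the $g_\theta$-geodesic from $y$ to $x$.

\subsection{Dependence of geodesics on parameters}

Derivatives are taken in the lifts of a fixed finite atlas, and $y$ is never differentiated. We call a function \emph{tame} if its derivatives of order $k$ in the remaining variables, the $\theta_j$ included, are bounded by $C_k(1+r)^{C_k}$ for each $k$. The constants must not depend on $y$ or on the indices $j$. For maps into $\tilde X$ we require this for $k\ge1$.

\begin{lem}\label{tame}
The map $(\theta,x,\tau)\mapsto c(\tau)$ is tame. On $\{r\ge\frac12\}$ so are $r$, $W$ and $\Div W$.
\end{lem}
\begin{proof}
Freeze a value of $\theta$, and let $\nabla$ and $R$ be the connection and curvature of that metric. For nearby $\theta'$ the geodesic equation is $\nabla_\tau\dot c=\Xi_{\theta'}(\dot c,\dot c)$, with a tensor $\Xi_{\theta'}$ that vanishes at $\theta'=\theta$. Let $s_1,\dots,s_k$ be coordinates of $(\theta',x)$ and put $Y=\nabla_{s_k}\cdots\nabla_{s_2}\partial_{s_1}c$. Differentiating the equation and commuting derivatives gives, at $\theta'=\theta$,
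\[
 \nabla_\tau^2Y+R(Y,\dot c)\dot c=F,\qquad Y(0)=0,\quad |Y(1)|\le C_k.
\]
Here $F$ is a polynomial in $\dot c$, in the analogous fields of order less than $k$, and in their $\tau$-derivatives. Its coefficients are tensors bounded in $C^\infty$. Since $|\dot c|=r$, induction on $k$ bounds $F$ and its $\tau$-derivatives polynomially in $r$.

The curvature is negative, so $|Y|''\ge-|F|$ in the sense of distributions. Hence $|Y|\le C_k+\sup|F|$. The equation now bounds $\nabla_\tau^2Y$, interpolation bounds $\nabla_\tau Y$, and differentiation of the equation bounds the higher $\tau$-derivatives. The last assertion follows from $r=|\dot c(1)|$ and $W=\dot c(1)/r$.
\end{proof}

The set $B^*=\{|\xi|_{g_*}\le2\}\subset T^*X$ contains the unit covectors of every $g_\theta$. For a real function $p\in C^\infty(B^*)$ define
\begin{gather}
 \Theta_p(\theta,x,y)=\exp\int_1^r\Big(p(dr)-\tfrac12\Div W\Big)\big(c(s/r)\big)\,ds,\\
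 Z_{p,T}(\theta)=1+\int_D\int_{2\le r_*\le4T}\Theta_p^2\,e^{-(r-T)^2}\,dx\,dy,\\
 \Lambda_\theta(p)=\max\Big\{0,\ \limsup_{t\to\infty}\frac1t\log\int_{T_1^*X}\exp\Big(\int_0^tp\circ G_s\,ds\Big)d\mu_L\Big\}.
\end{gather}
In the last line $G_s$ and $\mu_L$ are the geodesic flow and the Liouville measure of $g_\theta$.

\begin{lem}\label{weight}
For $T\ge1$ we have $|\partial_\theta^\alpha Z_{p,T}|\le CT^CZ_{p,T}$, with $C$ depending on $p$ and $|\alpha|$. Moreover, for each $\theta$,
\[
 \limsup_{T\to\infty}\frac1T\log Z_{p,T}(\theta)\le\Lambda_\theta(2p).
\]
\end{lem}
\begin{proof}
The logarithm of the integrand is tame by Lemma \ref{tame}, and the domain of integration does not depend on $\theta$. This gives the first claim. In polar coordinates about $y$ the logarithmic radial derivative of the volume density is $\Div W$. Therefore
\[
 Z_{p,T}\le1+C\int_1^\infty e^{-(t-T)^2}\int_{T_1^*X}\exp\Big(2\int_0^tp\circ G_s\,ds\Big)d\mu_L\,dt,
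\]
which gives the second claim.
\end{proof}

\subsection{The transport equations}

Fix a Hermitian bundle $E\to X$, a unitary connection $\nabla^0$ on it, and an integer $d\ge1$. Let $\Delta_\theta=(\nabla^0)^*\nabla^0$, formed with $g_\theta$. A \emph{datum} is a tuple
\[
 Q=(\mathcal A_0,\dots,\mathcal A_d,b),
\]
where $\mathcal A_k$ is a differential operator on $E$ of order at most $k$ and $b\in C^\infty(X\times X;E\boxtimes E^*)$. The data form a separable complex Fr\'echet space which does not depend on $\theta$.

Put $\mathcal A(h)=\sum h^k\mathcal A_k$. Let $\sigma_Q$ be the sum over $k$ of the symbols of order $k$ of the $\mathcal A_k$, and let $\RE\sigma_Q$ be its Hermitian part. We call $Q$ \emph{admissible} if $\RE\sigma_Q$ is a scalar function, which we then denote by $p_Q$. Consider
\begin{gather}\label{evolution}
 \mathcal L=\partial_t+\frac{\I}{2h}(h^2\Delta_\theta-1)-\mathcal A(h),
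\end{gather}
acting in $(t,x)\in\R\times\tilde X$. Since $|dr|=1$, for $x\ne y$ we have
\begin{gather}
 e^{-\I r/h}\mathcal L\,e^{\I r/h}=\mathcal L_0+\sum_{l=1}^dh^l\mathcal L_l,\\ \nonumber
 \mathcal L_0=\partial_t+\nabla^0_W+\tfrac12\Div W-\sigma_Q(dr).
\end{gather}
For $l\ge1$ the $\mathcal L_l$ are differential operators in $x$ whose coefficients are tame on $\{r\ge\frac12\}$.

Fix a smooth function $\chi_0$ of $r_*$, supported in $[2,20]$ and equal to $1$ on $[\frac52,16]$. Define $v_j(t,x,y)\in\operatorname{Hom}(E_y,E_x)$ for $t\ge0$ by
\begin{gather}\label{transport}
 \mathcal L_0v_j=-\sum_{l=1}^{\min(j,d)}\mathcal L_lv_{j-l},\qquad v_0|_{t=0}=\chi_0b,\quad v_j|_{t=0}=0\ \ (j\ge1).
\end{gather}
These are linear ordinary differential equations along the rays from $y$. The solutions are smooth and $\Gamma$-invariant, and by (\ref{compare}) they are supported in $\{1\le r-t\le40\}$. They depend continuously and holomorphically on $Q$.

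\begin{pro}\label{amplitudes}
Suppose that $\RE\sigma_Q\le p+1/N$ on $B^*$, where $p\in C^\infty(B^*)$ is real and $N\in\N$. Then every derivative of $v_j$ in $(\theta,t,x)$ satisfies
\[
 |\partial^\alpha v_j|\le C(1+t)^Ce^{t/N}\Theta_p .
\]
The constant depends only on $p$, $j$, $|\alpha|$ and a bound for $\|Q\|_{C^k}$, where $k$ is determined by $j$, $|\alpha|$ and $d$.
\end{pro}
\begin{proof}
We work in $\{\frac12<r-t<41\}$. The characteristic ending at $(t,x)$ is $\tau\mapsto(t\tau,x_\tau)$, $0\le\tau\le1$, where $x_\tau=c(1-t(1-\tau)/r)$. It is tame. Along it $V(\tau)=v_j(t\tau,x_\tau,y)$ satisfies
\begin{gather}\label{ode}
 \nabla^0_\tau V=t\big(\sigma_Q(dr)-\tfrac12\Div W\big)(x_\tau)\,V+F,
\end{gather}
where $F$ is $t$ times the right hand side of (\ref{transport}). Put $\Psi(\tau)=e^{t\tau/N}\Theta_p(\theta,x_\tau,y)$. The Hermitian part of the coefficient in (\ref{ode}) is at most $\Psi'/\Psi$. Hence
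\begin{gather}\label{gronwall}
 \frac{|V(\tau)|}{\Psi(\tau)}\le\frac{|V(0)|}{\Psi(0)}+\int_0^1\frac{|F|}{\Psi},
\end{gather}
and $\Psi(0)$ is bounded below.

A covariant derivative of $V$ in $(\theta,t,x)$ solves (\ref{ode}) with the same coefficient and a new source. This source is a combination, with tame coefficients, of derivatives of $V$ of lower order and of derivatives of $v_0,\dots,v_{j-1}$ at $(t\tau,x_\tau)$. By induction on $j$ and then on the order, it is bounded by $C(1+t)^C\Psi(\tau)$. The initial value is tame. So (\ref{gronwall}) applies again, and $\tau=1$ gives the claim.
\end{proof}

\section{Asymptotic orthogonality of geodesics}\label{orth}

For $x,y\in D$ and $\gamma\in\Gamma$, let $c_\gamma$ be the projection to $X$ of the unit speed geodesic from $y$ to $\gamma x$. Its length is $\ell_\gamma(\theta)=r_\theta(\gamma x,y)$. We first show that few of these lengths can respond in nearly the same way to all changes of the potential.

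\subsection{Separation of geodesics by potentials}

\begin{lem}\label{separate}
For each $\kappa\ge4$ there is $C_\kappa$ such that the following holds for large $T$. Suppose that $\ell_\gamma,\ell_{\gamma'}\in[1,2T]$ and that some point of $c_{\gamma'}$ has distance more than $T^{-\kappa}$ from $c_\gamma$. Then
\[
 |\partial_{\theta_j}(\ell_{\gamma'}-\ell_\gamma)|\ge e^{-\sqrt T}\qquad\text{for some }j\le T^{C_\kappa}.
\]
\end{lem}
\begin{proof}
By the first variation formula, $\partial_{\theta_j}(\ell_{\gamma'}-\ell_\gamma)=c_jI(e_j)$, where
\[
 I(\psi)=\frac12\Big(\int_{c_{\gamma'}}-\int_{c_\gamma}\Big)(\I\partial\bar\partial\psi)(\dot c,J\dot c)\,dt .
\]
Take holomorphic coordinates $w$ centered at the given point, translated from a fixed finite atlas, and a cutoff $\chi$ equal to $1$ near $0$. Put
\[
 \psi=\chi(w)\log(|w|^2+\delta^2),\qquad\delta=T^{-2\kappa-2}.
\]
The logarithm is plurisubharmonic, so $\I\partial\bar\partial\psi\ge-C\omega_\theta$ everywhere. On $\{|w|\le\delta\}$ we have $\I\partial\bar\partial\psi\ge C^{-1}\delta^{-2}\omega_\theta$, and $c_{\gamma'}$ spends a time at least $\delta/C$ in this ball. Along $c_\gamma$ we have $|\partial\bar\partial\psi|\le CT^{2\kappa}$. Thus for large $T$
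\[
 I(\psi)\ge C^{-1}\delta^{-1}-CT^{2\kappa+1}\ge1 .
\]

Expand $\psi=\sum\psi_je_j$. We have $\|\psi\|_{C^k}\le C_k\delta^{-k}$ for $k\ge1$. By Weyl's law and Sobolev's inequality there is $k=k(n)$ with
\[
 |\psi_j|\,(1+\|e_j\|_{C^2})\le C\delta^{-k}j^{-2}.
\]
Since $|I(e_j)|\le CT\|e_j\|_{C^2}$, the terms with $j>T^2\delta^{-k}$ contribute less than $\frac12$ to $I(\psi)$. So $|I(e_j)|\ge\delta^k/C$ for some $j\le T^2\delta^{-k}$. For such $j$, (\ref{decay}) gives $c_j\ge\exp(-T^{1/3})$ when $T$ is large.
\end{proof}

\begin{lem}\label{count}
There is $C_1$ such that the following holds for each $\kappa\ge4$ and large $T$. If $\ell_\gamma\in[1,2T]$, then at most $e^{C_1T/\kappa}$ elements $\gamma'$ have $\ell_{\gamma'}\in[1,2T]$ and $c_{\gamma'}$ contained in the closed $T^{-\kappa}$-neighbourhood of $c_\gamma$.
\end{lem}
\begin{proof}
Cut $c_\gamma$ into at most $3T$ arcs of length at most $1$, and consider a subarc of $c_{\gamma'}$ of length $1$. It has two points, at least $1/(4T)$ apart, which lie within $T^{-\kappa}$ of the same arc of $c_\gamma$. The unit vector pointing from one point to another at distance $\rho\le3$ is a $C/\rho$-Lipschitz function of the two points. Hence there are $t_1$ in our subarc and $s_1\in[0,2T]$ such that $\dot c_{\gamma'}(t_1)$ is within $CT^{1-\kappa}$ of $\pm\dot c_\gamma(s_1)$.

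In time $t$ the geodesic flow expands distances by at most $Ce^{C_0|t|}$. Put $\tau=C_0^{-1}(\kappa-2)\log T$ and extend $c_\gamma$ to a complete geodesic. For large $T$ and $|t|\le\tau+1$, the points $c_{\gamma'}(t_1+t)$ and $c_\gamma(s_1\pm t)$ stay within distance $1$. The same then holds for suitable lifts.

Let $\tilde c$ be a fixed lift of $c_\gamma$. We have shown that every subarc of length at most $\tau$ of the geodesic from $y$ to $\gamma'x$ has its endpoints within a bounded distance of $g\tilde c(i)$ and $g\tilde c(i')$, for some $g\in\Gamma$ and integers $|i|,|i'|\le3T$. Given $i$ and the translate of $D$ containing the first endpoint, there are boundedly many choices of $g$. So the second endpoint lies in one of at most $CT^2$ translates of $D$. Cutting the geodesic into such subarcs leaves at most $(CT^2)^{2T/\tau+1}$ possibilities for $\gamma'$. This is at most $e^{C_1T/\kappa}$ for large $T$, with $C_1=9C_0$.
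\end{proof}

\subsection{The mean square of the kernel}

Let $v(\theta,x,y)\in\operatorname{Hom}(E_y,E_x)$ be smooth, $\Gamma$-invariant and supported in $\{1\le r-T\le40\}$. It defines a kernel
\begin{gather}
 K_\lambda[v](x,y)=\sum_{\gamma\in\Gamma}e^{\I\lambda\ell_\gamma}\,v(\theta,\gamma x,y)
\end{gather}
on $X\times X$. We write $\|K_\lambda[v]\|$ for its $L^2$-norm.

\begin{pro}\label{meansquare}
Given $p$ and $N$, there is $k_0$ with the following property. Suppose that $|\partial_\theta^\alpha v|\le C_2T^{C_2}e^{T/N}\Theta_p$ for $|\alpha|\le k_0$. Then
\[
 \Ex\big(Z_{p,T}^{-1}\,\|K_\lambda[v]\|^2\big)\le e^{3T/N}
\]
for all $T\ge T_0(p,N,C_2)$ and all $\lambda\ge e^{T/N}$.
\end{pro}
\begin{proof}
Choose $\kappa\ge4$ with $C_1/\kappa\le1/(2N)$. Let $\nabla'$ be the gradient in the variables $\theta_j$ with $j\le T^{C_\kappa}$, and put $\delta=e^{-T/(4N)}$. Fix $x,y\in D$ and write
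\[
 |K_\lambda[v]|^2=\sum_{\gamma,\gamma'}e^{\I\lambda\Phi}\langle v_\gamma,v_{\gamma'}\rangle,\qquad
 \Phi=\ell_\gamma-\ell_{\gamma'},\quad v_\gamma=v(\theta,\gamma x,y).
\]
Only elements with $T/2\le r_*(\gamma x,y)\le4T$ occur. This gives a set of at most $e^{CT}$ pairs, independent of $\theta$. Take a smooth $0\le\chi\le1$ which equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$. Split each term by means of $\chi(\delta^{-2}|\nabla'\Phi|^2)$.

Consider first the part containing $\chi$. For large $T$ we have $2\delta<e^{-\sqrt T}$. By Lemmas \ref{separate} and \ref{count}, for each $\theta$ and $\gamma$ at most $e^{T/(2N)}$ elements $\gamma'$ give a non-zero term, and symmetrically. So this part is at most $e^{T/(2N)}\sum_\gamma|v_\gamma|^2$ in absolute value. Its integral over $D\times D$ is bounded by
\[
 CT^{2C_2}e^{5T/(2N)}Z_{p,T}(\theta).
\]

In the part containing $1-\chi$ we divide by $Z_{p,T}$, take the expectation, and integrate by parts $k_0$ times using
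\[
 e^{\I\lambda\Phi}=\frac{\nabla'\Phi}{\I\lambda|\nabla'\Phi|^2}\cdot\nabla' e^{\I\lambda\Phi}.
\]
The densities are smooth and compactly supported, so there are no boundary terms. A derivative of fixed order of their product has bounded $L^1$-norm. The number of variables is polynomial in $T$, and so are the derivatives of $\Phi$ and of $Z_{p,T}^{-1}$, by Lemmas \ref{tame} and \ref{weight}. On the support we have $|\nabla'\Phi|\ge\delta$. Each integration by parts therefore gains a factor $(\lambda\delta^2)^{-1}\le e^{-T/(2N)}$, up to powers of $T$.

Since $\Theta_p\le e^{CT}$, the sum over all pairs is bounded by a power of $T$ times $e^{C'T-k_0T/(2N)}$, where $C'$ depends only on $p$. It suffices to take $k_0>2NC'$.
\end{proof}

\subsection{All operators at once}

Let $K_j(\theta,Q,\lambda,T)=K_\lambda[v_j|_{t=T}]$, with $v_j$ given by (\ref{transport}). From now on $T$ is an integer. Put $I_T=[e^{T/N},3e^{T/N}]$.

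\begin{theorem}\label{uniform}
For almost every $\theta\in\mathcal B$ the following holds. For all $N$ and $j$, and for every compact set $\mathcal C$ of admissible data,
\begin{gather}\label{pressure}
 \limsup_{T\to\infty}\frac1T\log\sup_{Q\in\mathcal C,\ \lambda\in I_T}\|K_j(\theta,Q,\lambda,T)\|^2
 \le\sup_{Q\in\mathcal C}\Lambda_\theta(2p_Q)+\frac7N .
\end{gather}
\end{theorem}
\begin{proof}
Fix $N$, $j$ and an admissible $Q^0$, and put $p=p_{Q^0}$. Take $k_0$ from Proposition \ref{meansquare}, and then $k$ from Proposition \ref{amplitudes} for $|\alpha|\le k_0$. Choose $\epsilon>0$ such that $\|Q-Q^0\|_{C^k}\le2\epsilon$ implies $|\sigma_Q-\sigma_{Q^0}|\le1/N$ on $B^*$. For these $Q$, Proposition \ref{meansquare} applies with uniform constants to $v_j$ and to $rv_j$. Now $\partial_\lambda K_\lambda[v]=\I K_\lambda[rv]$, and
\[
 \sup_{I_T}\|K_\lambda\|^2\le\int_{I_T}\big(2\|K_\lambda\|^2+\|\partial_\lambda K_\lambda\|^2\big)d\lambda .
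\]
So $F_T(\theta,Q)=Z_{p,T}^{-1}\sup_{\lambda\in I_T}\|K_j\|^2$ satisfies, for large $T$,
\begin{gather}\label{fixedQ}
 \Ex F_T(\cdot,Q)\le6e^{4T/N}\qquad\text{if }\|Q-Q^0\|_{C^k}\le2\epsilon .
\end{gather}

Next we move a supremum over $Q$ inside the expectation. A datum is a smooth section of a bundle over $X$ together with one of a bundle over $X\times X$. Interlace the eigenbases of Laplacians on these two bundles to get a sequence $(Q_l)$, and expand $Q=Q^0+\sum q_lQ_l$. For some $k'$ we have
\[
 |q_l|\,\|Q_l\|_{C^k}\le Cl^{-4}\|Q-Q^0\|_{C^{k'}}.
\]
Put $R_l=\epsilon\, l^{-2}/\|Q_l\|_{C^k}$. Then $Q^0$ has an open neighbourhood $\mathcal V$ on which $|q_l|\le R_l/(2l^2)$ for all $l$. The bound (\ref{fixedQ}) applies whenever $|q_l|\le R_l$ for all $l$.

Suppose that $q_l=0$ for $l>l_0$. Since $K_j$ is holomorphic in $Q$, the function $F_T$ is continuous and plurisubharmonic in $q_1,\dots,q_{l_0}$. Apply the Poisson inequality in each variable. The supremum of $F_T$ over $\{|q_l|\le R_l/(2l^2)\}$ is at most its mean over the torus $\{|q_l|=R_l\}$, multiplied by
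\[
 \prod_{l=1}^\infty\frac{1+1/(2l^2)}{1-1/(2l^2)}<\infty .
\]
Take expectations and let $l_0\to\infty$. Monotone convergence and continuity in $Q$ give
\[
 \Ex\sup_{Q\in\mathcal V}F_T(\cdot,Q)\le Ce^{4T/N}.
\]
By the Borel--Cantelli lemma, almost surely $\sup_{\mathcal V}F_T\le e^{5T/N}$ for all large $T$. Lemma \ref{weight} then bounds the left hand side of (\ref{pressure}), with $\mathcal V$ in place of $\mathcal C$, by $\Lambda_\theta(2p)+5/N$. For every admissible $Q\in\mathcal V$ this is at most $\Lambda_\theta(2p_Q)+7/N$.

The space of data is second countable, so countably many sets $\mathcal V$ cover the admissible data. Discard the null sets belonging to these $\mathcal V$, for all $N$ and $j$. Finitely many of the $\mathcal V$ cover $\mathcal C$, and the theorem follows.
\end{proof}

\section{Quantum unique ergodicity for Laplace type operators}

By a \emph{Laplace type operator} we mean $H=\nabla^*\nabla+V$, where $\nabla$ is a smooth unitary connection on a Hermitian bundle $E$ and $V$ is a smooth Hermitian endomorphism. Let $\phi_k$ be normalized eigensections with eigenvalues tending to infinity. Along a subsequence,
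\[
 \langle A\phi_k,\phi_k\rangle\to\nu(\sigma_A)\qquad\text{for all }A\in\PsDO^0_{cl}(X;E),
\]
where $\nu$ is a state on $C(T_1^*X;\pi^*\End E)$. Such a state is called a \emph{quantum limit} of $H$. By Egorov's theorem for systems \cite{De,JS}, it is invariant under the flow $\beta_t$ given by $\nabla$-parallel transport along geodesics.

\begin{theorem}\label{main}
For almost every $\theta\in\mathcal O$ the metric $g_\theta$ has the following property. Let $H$ be any Laplace type operator on any Hermitian bundle over $X$. Then every quantum limit of $H$ has the form
\begin{gather}\label{density}
 \nu(a)=\int_{T_1^*X}\tr(\varrho\,a)\,d\mu_L,
\end{gather}
where $\varrho$ is a $\beta_t$-invariant measurable section of $\pi^*\End E$ with $\varrho\ge0$ and $\tr\varrho=1$ almost everywhere. In particular $\nu$ agrees with $\mu_L$ on scalar symbols.
\end{theorem}

Up to isometry there are countably many Hermitian bundles over $X$. We may therefore fix $\theta\in\mathcal B$ for which Theorem \ref{uniform} holds for all $E$ and $d$. The rest of the argument is deterministic. It starts from a standard reproducing formula, which for functions is \cite[Lemma 5.1.3]{So}.

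\begin{lem}\label{reproduce}
There is a bounded family $(b_\lambda)_{\lambda\ge1}$ in $C^\infty(X\times X;E\boxtimes E^*)$ such that, if $H\phi=\lambda^2\phi$ and $\|\phi\|=1$, then
\[
 \phi(x)=\lambda^{\frac{n-1}2}\int_{\tilde X}e^{\I\lambda r}\chi_0\,b_\lambda(x,y)\phi(y)\,dy+O_{L^2}(\lambda^{-\infty}).
\]
\end{lem}
\begin{proof}
Take $\chi\in C_c^\infty(6,8)$ with integral $2$. The operator
\[
 \int\chi(t)e^{\I\lambda t}\cos(t\sqrt H)\,dt
\]
multiplies $\phi$ by $1+O(\lambda^{-\infty})$. These times are below the injectivity radius. By the Hadamard parametrix (see \cite[Chapter 2]{BGP} for bundles), the kernel of $\chi(t)\cos(t\sqrt H)$ is supported in $\{r\le t\}$ and conormal to $\{r=t\}$, with a symbol of order $(n-1)/2$. So the kernel of our operator is $e^{\I\lambda r}$ times a symbol of order $(n-1)/2$ in $\lambda$. It vanishes for $r\ge8$ and is $O(\lambda^{-\infty})$ for $r\le6$. By (\ref{compare}), $\chi_0=1$ on $\{5\le r\le8\}$. Cutting off the region $\{r\le5\}$ gives the claim.
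\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu$ be the limit along a sequence of normalized eigensections $\phi$ with eigenvalues $\lambda^2=h^{-2}$. Let $a$ be a real smooth function on $T^*X$ which is a homogeneous polynomial of degree $d\ge1$ in each fiber, and put $\bar a=\int a\,d\mu_L$. We first show that $\nu(a)=\bar a$.

Choose a symmetric differential operator $A$ on $E$ with principal symbol $a\,\mathrm{Id}$, and put $A_h=h^dA-\bar a$. For large $C$ the operator $A(H+C)^{-d/2}$ has order zero. Hence
\begin{gather}\label{observable}
 \|A_h\phi\|=O(1),\qquad\langle\phi,A_h\phi\rangle\to\nu(a)-\bar a .
\end{gather}

Fix $\eta>0$. By the large deviation bound for geodesic flows in negative curvature \cite{Ki,BR}, there is $\epsilon>0$ with
\[
 \mu_L\Big\{\Big|\frac1t\int_0^ta\circ G_\tau\,d\tau-\bar a\Big|\ge\eta\Big\}\le Ce^{-\epsilon t}.
\]
Splitting the integral that defines $\Lambda_\theta$ along this set gives $s>0$ such that
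\begin{gather}\label{ld}
 \Lambda_\theta\big(2s'(a-\bar a)\big)\le2s\eta\qquad\text{for }-s\le s'\le s .
\end{gather}

The difference $B=H-\Delta_\theta$ is symmetric of order at most one. For $z\in\C$ with $|z|\le s$, consider the datum given by
\[
 \mathcal A(h)=zA_h-\frac{\I h}2B,\qquad b=b_\lambda .
\]
The symbol of $B$ is Hermitian, so this datum is admissible, with $p_Q=(\RE z)(a-\bar a)$. Bounded sets in $C^\infty$ are relatively compact. Hence all these data lie in one compact set of admissible data for which (\ref{ld}) applies. The operator (\ref{evolution}) becomes
\[
 \mathcal L=\partial_t+\frac{\I}{2h}(h^2H-1)-zA_h .
\]

Fix $N$ and put $T=\lfloor N\log\lambda\rfloor$, so that $\lambda\in I_T$. For $0\le t\le T$ define
\[
 w_z(t,x)=\lambda^{\frac{n-1}2}\sum_{j<M}h^j\int_{\tilde X}e^{\I\lambda r}v_j(t,x,y)\phi(y)\,dy .
\]
This is a smooth section over $X$, holomorphic in $z$. By Lemma \ref{reproduce}, $w_z(0)=\phi+O(h)$, and $w_z(0)$ does not depend on $z$. By (\ref{transport}), Proposition \ref{amplitudes} and the exponential volume bound on $\tilde X$,
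\[
 \|\mathcal Lw_z(t)\|\le C_MT^{C_M}e^{CT}h^{M-n},
\]
where $C$ is independent of $M$. We fix $M>CN+n+1$. Then $\mathcal Lw_z=O(h)$ in $L^2$, uniformly in $t$ and $z$.

Consider the holomorphic function $f(z)=\langle w_z(T),\phi\rangle$ on $\{|z|\le s\}$. For imaginary $z$ the operator $\mathcal L-\partial_t$ is skew-symmetric, so $\frac{d}{dt}\|w_z\|\le\|\mathcal Lw_z\|$. Thus
\begin{gather}\label{axis}
 |f(z)|\le1+o(1)\qquad\text{if }\RE z=0 .
\end{gather}
The same estimate for $w_0-\phi$ gives $w_0(t)=\phi+o(1)$, uniformly on $[0,T]$. Since $(h^2H-1)\phi=0$,
\[
 f(z)=\langle w_z(0),\phi\rangle+\int_0^T\Big(z\langle w_z,A_h\phi\rangle+\langle\mathcal Lw_z,\phi\rangle\Big)dt .
\]
By (\ref{observable}) and Cauchy's estimate for the last term,
\begin{gather}\label{origin}
 f(0)\to1,\qquad f'(0)/T\to\nu(a)-\bar a .
\end{gather}
On the whole disc $|f(z)|\le C\lambda^{(n-1)/2}\sum_{j<M}\|K_j\|$. By Theorem \ref{uniform} and (\ref{ld}), for large $\lambda$,
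\begin{gather}\label{disc}
 |f(z)|\le e^{\beta T},\qquad\beta=s\eta+\frac{n+4}N .
\end{gather}

The function $\frac4\pi|\RE\arctan(z/s)|$ is harmonic in each half of the disc. It vanishes on the imaginary diameter and equals $1$ on the two arcs. By (\ref{axis}), (\ref{disc}) and the maximum principle,
\[
 \log|f(z)|\le o(1)+\frac{4\beta T}\pi\,|\RE\arctan(z/s)| .
\]
So the functions $\zeta\mapsto f(\zeta/T)$ form a normal family. A limit $F$ is entire and satisfies
\[
 |F(\zeta)|\le\exp\Big(\frac{4\beta}{\pi s}|\RE\zeta|\Big).
\]
By (\ref{origin}) we have $F(0)=1$, and $F'(0)$ is the real number $\nu(a)-\bar a$. Comparing derivatives along the real axis gives
\[
 |\nu(a)-\bar a|\le\frac4\pi\Big(\eta+\frac{n+4}{Ns}\Big).
\]
Let $N\to\infty$ and then $\eta\to0$. This proves $\nu(a)=\bar a$.

The functions $a$ span a dense subspace of $C(T_1^*X)$, so $\nu=\mu_L$ on all scalar symbols. For a Hermitian matrix symbol $a$ we have $-|a|\le a\le|a|$, where $|a|$ is the pointwise operator norm. Positivity gives $|\nu(a)|\le\int|a|\,d\mu_L$. Hence $\nu$ extends to $L^1$ and is given by a bounded density $\varrho\ge0$. Its trace is $1$ by the scalar case, and it is invariant because $\nu$ is.
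\end{proof}

\begin{cor}
Let $g_\theta$ be as in Theorem \ref{main}. On every connected finite cover $X'$ of $X$, every Laplace type operator on a line bundle has the Liouville measure as its only quantum limit.
\end{cor}
\begin{proof}
The push-forward of the operator to $X$ is of Laplace type. By (\ref{density}), a quantum limit on $T_1^*X'$ is an absolutely continuous invariant probability measure. The geodesic flow of $X'$ is ergodic.
\end{proof}

\begin{rem}
Theorem \ref{main} does not settle the conjecture of \cite{RS}. It gives no information about an individual metric, such as the K\"ahler--Einstein metric, and we obtain no rate of convergence. The lower bound for $c_j$ in (\ref{decay}) also excludes real-analytic random potentials. It would be interesting to know whether the theorem holds for those.
\end{rem}

\section{Quantum unique ergodicity for the Laplace-Beltrami operator}

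Let $g_\theta$ be as in Theorem \ref{main}. For geometric bundles the density $\varrho$ can be determined. Suppose that $E$ is associated with a unitary representation $U$ of $U(m)$ and carries the Levi-Civita connection. We also allow a twist by a line bundle with a unitary connection, which changes neither $\End E$ nor $\beta_t$. A $U(m-1)$-invariant subspace of $U$ defines a subbundle of $\pi^*E$. We call this subbundle irreducible if the subspace is.

\begin{pro}\label{polar}
Let $H$ be a Laplace type operator on $E$ with this connection. Let $P\in\PsDO^0_{cl}(X;E)$ be an orthogonal projection whose principal symbol projects onto an irreducible subbundle. Then every sequence of normalized eigensections in $\mathrm{Rg}(P)$ with eigenvalues tending to infinity has the quantum limit
\[
 \nu_P(a)=\frac1{\rk\sigma_P}\int_{T_1^*X}\tr(\sigma_P\,a)\,d\mu_L .
\]
\end{pro}
\begin{proof}
Let $\varrho$ be the density of the limit along a subsequence. As in \cite{JSZ}, we view it as a $U(m-1)$-equivariant function from $U_mX$ to $\End U$. It is invariant under the frame flow. By Proposition \ref{frame} it is a constant matrix, and by equivariance this matrix commutes with $U(m-1)$. Since $\nu(1-\sigma_P)=0$ and $\varrho\ge0$, we have $\varrho=\sigma_P\varrho\,\sigma_P$. Schur's lemma and $\tr\varrho=1$ give $\varrho=\sigma_P/\rk\sigma_P$. All subsequences thus have the same limit.
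\end{proof}

By the Weitzenb\"ock formula this applies to the Laplace-Beltrami operator $\Delta$ on $(p,q)$-forms. We recall its decomposition from \cite[Section 5]{JSZ}. Let $P_1,\dots,P_4$ be the orthogonal projections onto the closures of the ranges of $\partial\bar\partial$, $\partial^*\bar\partial^*$, $\partial\bar\partial^*$ and $\partial^*\bar\partial$. Let $L_t$ be the transversal Lefschetz operator of \cite{JSZ}, and let $P_{p,q,k}$ project onto the $(p,q)$-forms in $L_t^k\ker L_t^*$. The products $P_{p,q,k}P_i$ are pseudodifferential projections commuting with $\Delta$. They sum to the identity on the complement of the harmonic forms, and each of their principal symbols is zero or projects onto an irreducible subbundle. A projection with zero principal symbol has finite rank. Proposition \ref{polar} therefore gives the following.

\begin{theorem}\label{forms}
For almost every $\theta\in\mathcal O$ the following holds. Let $P$ be one of the projections $P_{p,q,k}P_i$, and let $\phi_j\in\mathrm{Rg}(P)$ satisfy
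\begin{gather*}
 \Delta\phi_j=\lambda_j\phi_j,\qquad\|\phi_j\|=1,\qquad\lambda_j\to\infty .
\end{gather*}
Then $\langle A\phi_j,\phi_j\rangle\to\nu_P(\sigma_A)$ for every $A\in\PsDO^0_{cl}(X;\wedge^{p,q}X)$.
\end{theorem}

Up to harmonic forms, the range of $P_{p,q,0}P_2$ is the space of primitive co-closed $(p,q)$-forms.

\begin{cor}
For almost every $\theta\in\mathcal O$, every sequence of normalized primitive co-closed $(p,q)$-eigenforms with eigenvalues tending to infinity satisfies (\ref{queforms}). In particular, if $F$ is a continuous endomorphism of the bundle $\wedge_0^{p,q}X$ of primitive forms, then
\[
 \int_X\langle F\phi_j,\phi_j\rangle\,dV\to\frac1{\mathrm{Vol}(X)\,\rk\wedge_0^{p,q}X}\int_X\tr F\,dV .
\]
\end{cor}
\begin{proof}
The average of $\sigma_P$ over a fiber of $T_1^*X$ commutes with $U(m)$, which acts irreducibly on the primitive $(p,q)$-forms. It is therefore a multiple of the identity of $\wedge_0^{p,q}X$.
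\end{proof}

\section{Quantum unique ergodicity for Spin$^{\C}$-Dirac operators}

Let $L$ be a holomorphic line bundle with a Hermitian metric, and let $S=\wedge^{0,*}X\otimes L$. The associated Spin$^{\C}$-Dirac operator is
\[
 \mathcal D=\sqrt2\,(\bar\partial+\bar\partial^*).
\]
By the Lichnerowicz formula, $\mathcal D^2$ is a Laplace type operator for the product of the Levi-Civita and Chern connections. For $1\le k\le m$ let $\Pi_k$ be the orthogonal projection onto the closure of
\[
 \bar\partial\,C^\infty(X;\wedge^{0,k-1}X\otimes L)\oplus\bar\partial^*C^\infty(X;\wedge^{0,k}X\otimes L).
\]
It is pseudodifferential and commutes with $\mathcal D$ \cite[Section 6]{JSZ}. Put
\[
 R_k^\pm=\tfrac12(1\pm\mathrm{sign}\,\mathcal D)\,\Pi_k .
\]
The range of $\sigma_{\Pi_k}$ consists of two copies of the irreducible representation $\wedge^{k-1}\overline{\C}{}^{m-1}$ of $U(m-1)$, and the symbol of $\mathcal D$ exchanges them. So $\sigma_{R_k^\pm}$ projects onto a single copy.

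\begin{theorem}\label{dirac}
For almost every $\theta\in\mathcal O$ the following holds, simultaneously for all holomorphic line bundles $L$ and all Hermitian metrics on them. Suppose that
\begin{gather*}
 \mathcal D\phi_j=\lambda_j\phi_j,\qquad\|\phi_j\|=1,\qquad\lambda_j\to\pm\infty .
\end{gather*}
If $\phi_j\in\mathrm{Rg}(\Pi_k)$, then $\langle A\phi_j,\phi_j\rangle\to\nu_{R_k^\pm}(\sigma_A)$ for every $A\in\PsDO^0_{cl}(X;S)$. In general, every quantum limit of $(\phi_j)$ is a convex combination of the $m$ states $\nu_{R_1^\pm},\dots,\nu_{R_m^\pm}$.
\end{theorem}
\begin{proof}
The null set in Theorem \ref{main} does not depend on the operator, so the first statement is Proposition \ref{polar}. For a general sequence, the proof of that proposition shows that $\varrho$ is a constant matrix commuting with $U(m-1)$ and supported on the range of $\sum_k\sigma_{R_k^\pm}$. This range is the direct sum of the representations $\wedge^{k-1}\overline{\C}{}^{m-1}$, which are irreducible and pairwise inequivalent. By Schur's lemma $\varrho$ is a non-negative combination of the $\sigma_{R_k^\pm}$.
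\end{proof}

Each of these states occurs, since $R_k^\pm$ has infinite rank and commutes with $\mathcal D$. For almost every negatively curved K\"ahler metric, the symmetries $\Pi_k$ are thus the only obstruction to quantum unique ergodicity for eigenspinors of positive or of negative energy.

\end{document}
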